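# Toward a tame Abhyankar conjecture for simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U$ be a smooth curve with at least three punctures over an algebraically closed field of characteristic $p$. We show that every finite simple group of Lie type, outside a finite list, is the Galois group of a tamely ramified cover of $U$. The list depends neither on $p$ nor on $U$. As a consequence, all but finitely many nonabelian finite simple groups are Galois groups of tame three-point covers of the projective line in every characteristic.

## 1. Introduction

Let $U$ be the complement of $r\ge1$ points in a smooth projective curve of genus $g$ over an algebraically closed field. In characteristic $0$, a finite group is the Galois group of an étale cover of $U$ exactly when it has $2g+r-1$ generators. In characteristic $p$ all these groups still occur, by Abhyankar's conjecture ([Ra1], [Ha]). But the covers supplied by its proof are wildly ramified, and one is left to ask which inertia groups are possible.

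Over the affine line wild inertia is unavoidable. There Obus [Ob1] realizes many inertia groups for $PSL_2(\ell)$, by extracting them from three-point covers with *bad* reduction. We consider the complementary question of when wild inertia can be avoided altogether. Equivalently, we ask which groups admit a cover in characteristic $0$ with *good* reduction. For groups of order prime to $p$ this is answered by Grothendieck [SGA1]. In general there is not even a conjectural answer, and some groups with $2g+r-1$ generators do not occur (see [BBCL, §1.1]).

The published results on simple groups concern special families. The criteria of Raynaud [Ra2] and Obus [Ob2] apply to certain three-point covers with cyclic $p$-Sylow subgroups. Bouw and Wewers [BW] treat three-point $SL_2(p)$-covers. Bell, Booher, Chen and Liu [BBCL] obtain tame three-point $A_n$-covers for infinitely many $n$ when $p\geq5$. Patching gives many groups over a generic curve [St], but it gives no information on a fixed curve over $\overline{\mathbb F}_p$. We prove the following.

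**Theorem 4.4.** *There is an absolute constant $c$ with the following property. Let $U$ be any smooth connected curve with at least three punctures over an algebraically closed field of any characteristic $p>0$. Then every finite simple group of Lie type of order greater than $c$ is a quotient of $\pi_1^t(U)$.*

**Corollary 5.3.** *There is an absolute constant $c'$ such that, for every prime $p$, every nonabelian finite simple group of order greater than $c'$ is the Galois group of a tame three-point cover of $\mathbb P^1$ over $\overline{\mathbb F}_p$.*

We do not decide whether any particular cover has good reduction. Instead we count covers with weights for which those with bad reduction cancel (§3). We then choose the weights so that disconnected covers can be removed by inclusion–exclusion, leaving a nonzero total (§4).

The $p$-adic argument in §3 is in the spirit of the uniform divisibility statement for generating tuples behind the recent preprint [Op] on Alperin's weight conjecture, although we use no result from there. We prove the counting formula in full because we know no published reference. We claim no priority for it, or for the elementary treatment of $A_n$ in §5. Our main results depend on the classification of finite simple groups.

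## 2. Preliminaries

Throughout, $k$ is algebraically closed of characteristic $p$. A $G$-cover need not be connected. It is *tame* if its inertia groups have order prime to $p$, and we use this word in characteristic $0$ too. Class functions take values in $\overline{\mathbb Q}_p\cong\mathbb C$.

### 2.1. Tame fundamental groups

Let $X/k$ be a smooth projective connected curve of genus $g$, and let $\mathbf b=(b_1,\dots,b_r)$ be distinct points. Put
$$\Gamma_{g,r}=\Big\langle \alpha_1,\beta_1,\dots,\alpha_g,\beta_g,\gamma_1,\dots,\gamma_r\ \Big|\ \prod[\alpha_j,\beta_j]\prod\gamma_i=1\Big\rangle .$$
By [SGA1, XIII], $\pi_1^t(X\setminus\mathbf b)$ is a quotient of the profinite completion of $\Gamma_{g,r}$, and it is unchanged by extension of the algebraically closed base field. We fix compatible prime-to-$p$ roots of unity, and arrange that $\gamma_i$ maps to a canonical inertia generator above $b_i$.

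Consider a smooth lift of $(X,\mathbf b)$. By purity and Abhyankar's lemma, a tame cover of its geometric generic fiber comes from $\pi_1^t(X\setminus \mathbf b)$ exactly when it is unramified at the valuation defined by the special fiber.

Let $\varphi_1,\dots,\varphi_r$ be class functions on a finite group $G$ that vanish on elements of order divisible by $p$. Set
$$N(X,\mathbf b;\varphi_1,\dots,\varphi_r)=\sum_{\rho:\ \pi_1^t(X\setminus\mathbf b)\to G}\ \prod_i\varphi_i(\rho(\gamma_i)).$$
Write $N_g(\varphi_1,\dots,\varphi_r)$ for the same sum over all homomorphisms $\Gamma_{g,r}\to G$.

### 2.2. Characters of defect zero

The *codegree* of an irreducible character $\chi$ of $G$ is $|G|/\chi(1)$. If it is prime to $p$, then $\chi$ has *defect zero* and vanishes on elements of order divisible by $p$. In this case put $e=\chi(1)\chi/|G|$. This function is idempotent under convolution. Since central characters are integral,
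$$e(\gamma)\in |C_G(\gamma)|\cdot\overline{\mathbb Z}_p\qquad(\gamma\in G).\tag{2.1}$$

### 2.3. Groups of Lie type

Let $\mathbf G$ be a simple simply connected algebraic group in characteristic $\ell$, with Steinberg endomorphism $\sigma$. On characters of a stable maximal torus, $\sigma$ acts as $q$ times an isometry; $q$ is irrational for Suzuki and Ree groups. Put $G=\mathbf G^\sigma$ and $Z=Z(G)$. Up to finitely many exceptions, the groups $S=G/Z$ are the simple groups of Lie type.

Let $\mathbf T$ be a $\sigma$-stable maximal torus, $T=\mathbf T^\sigma$, and $W_T=N_G(\mathbf T)/T$. A character $\theta$ of $T$ is *in general position* if its stabilizer in $W_T$ is trivial. We use the following properties of Deligne–Lusztig induction, valid in any connected reductive group ([DL], [Ca, Ch. 7]).

* If $\theta$ is in general position, then $\pm R_T^G\theta$ is irreducible of degree $|G|_{\ell'}/|T|$, and it determines the conjugacy class of $(\mathbf T,\theta)$.
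* The values of $R_T^G\theta$ on unipotent elements are integers independent of $\theta$.
* If $f$ is supported on regular elements of $T$, then $R_T^Gf=\operatorname{Ind}_T^Gf$.
* If $\mathbf T$ lies in a stable Levi subgroup $\mathbf L$ of a stable parabolic $\mathbf P$, then $R_T^G\theta$ is induced from the inflation of $R_T^L\theta$ to $P$.

We also need three known facts about subgroups.

**Theorem 2.1.**

(a) ([GM, Theorem 3.6, Remark 3.7]) *In bounded rank, as $q\to\infty$, a proportion tending to $1$ of the elements $t\in G$ are regular semisimple and have the following property. Every maximal subgroup containing $t$ is $\mathbf K^\sigma$ for a maximal $\sigma$-stable subgroup $\mathbf K$ of maximal rank, and $t\in\mathbf K^\circ$.*

(b) ([FG, Theorem 7.7]) *Let $G$ be classical. Consider the maximal subgroups that are not reducible, imprimitive or of extension field type, nor orthogonal subgroups of a symplectic group in characteristic $2$. The proportion of elements lying in at least one of them decays exponentially with the rank, uniformly in $q$.*

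(c) *All but finitely many $S$ contain semisimple elements $x,y$ such that $\langle x,y^h\rangle=S$ for all $h\in S$.*

In large rank, (c) is given by the elements of [KLS, Lemma 5.3 and Table 1]. In bounded rank, almost all elements are semisimple, and a positive proportion of pairs generate invariably [GM, Theorems 1.4 and 3.5].

## 3. Counting tame covers

In this section $G$ is an arbitrary finite group.

**Theorem 3.1.** *If $\chi$ has defect zero, then for every $(X,\mathbf b)$,*
$$N(X,\mathbf b;\varphi_1,\dots,\varphi_{r-1},\chi)=N_g(\varphi_1,\dots,\varphi_{r-1},\chi).$$

We will replace $b_r$ by many generic branch points, each weighted by $e$. The covers with inseparable reduction then contribute a multiple of a high power of $p$.

### 3.1. Inseparable covers of the line

Let $\kappa$ be a purely inseparable extension of $k(u_1,\dots,u_n)^{\rm sep}$ of degree at most $p^\nu$. Let $w$ be the coordinate on $\mathbb P^1_\kappa$, and put $\Sigma=\{0,\infty,u_1,\dots,u_n\}$. Degrees and Euler characteristics are taken over $\kappa$.

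**Lemma 3.2.** *Let $C\to\mathbb P^1_\kappa$ be finite of degree $D$, with $C$ a regular curve, and let $\Sigma_C$ be the reduced preimage of $\Sigma$. Then*
$$-2\chi(\mathcal O_C)+\deg\Sigma_C\ \ge\ D\,(n-\nu-\log_pD).$$

*Proof.* We may assume that $C$ is connected, with function field $M$. The sheaf $\Omega^1_{C/k}$ is locally free of rank $n+1$, and its determinant is a dualizing sheaf for $C/\kappa$. So the left side is the degree of $\Omega^1_{C/k}(\log\Sigma_C)$.

Let $M_0$ be the separable closure of $\kappa(w)$ in $M$. Choose $h$ with $M^{p^h}\subseteq M_0$, and put $M_j=M_0M^{p^{h-j}}$. Then $M_h=M$ and $M_j=M_0M_{j+1}^p$. Let $C_j$ be the regular model of $M_j$, and let $\Omega_j=\Omega^1_{C_j/k}(\log\Sigma_{C_j})$. In the rest of this proof, degrees on $C_j$ are divided by $[M_j:\kappa(w)]$. Put $\lambda_j=\deg\Omega_j$. The bundle $\Omega^1_{\mathbb P^1_\kappa/k}(\log\Sigma)$ has degree $n$, and its pullback injects into $\Omega_0$. Hence $\lambda_0\ge n$.

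Let $\mathcal K,\mathcal I,\mathcal Q$ be the kernel, image and cokernel of the map from the pullback of $\Omega_j$ to $\Omega_{j+1}$. Write $[M_{j+1}:M_j]=p^s$. Each local ring of $C_{j+1}$ has a $p$-basis $y_1,\dots,y_s$ over that of $C_j$. It consists of lifts of a $p$-basis of the residue extension, together with a uniformizer if the ramification index is $p$.

The $d(y_i^p)$ are part of a basis of $\Omega_j$ and form a basis of $\mathcal K$, while the $dy_i$ form a basis of $\mathcal Q$. Above $\Sigma$ the same holds with $d\log$ in place of $d$. Thus $dy\mapsto d(y^p)$ identifies the Frobenius pullback of $\mathcal Q$ with $\mathcal K$. So $\deg\mathcal K=p\deg\mathcal Q$, and
$$\lambda_{j+1}=\tfrac1p\lambda_j+\big(1-\tfrac1p\big)\deg\mathcal I .$$

It remains to show that $\deg\mathcal I\ge n-\nu-s$. Since $M_j=M_0M_{j+1}^p$, the generic fiber of $\mathcal I$ is spanned by the global sections $d\log w$ and $da$, for $a\in\kappa$. It is a quotient of $\Omega^1_{\kappa(w)/k}\otimes M_{j+1}$ by a subspace of dimension $s$.

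The forms $\eta_i=d\log(1-u_i/w)$ are global sections of $\Omega^1_{\mathbb P^1_\kappa/k}(\log\Sigma)$ that vanish at $\infty$. Modulo $dw$, the form $\eta_i$ equals $-du_i/(w-u_i)$, and the $du_i$ span at least $n-\nu$ dimensions in $\Omega^1_{\kappa/k}$. So $\mathcal I$ has a generic basis of global sections that includes at least $n-\nu-s$ of the $\eta_i$. Their wedge product vanishes on that multiple of the pullback of $\infty$, which gives the bound. ∎

### 3.2. Generic branch points

Let $K$ be an algebraically closed field with a rank one valuation and residue field $k$. Let $X_K$ be a smooth projective connected curve of genus $g$, and let $B\subset X_K(K)$ be finite. Let $w:X_K\to\mathbb P^1$ be a map of degree $d$ such that the Gauss valuation of $K(w)$ is unramified in $K(X_K)$. Fix one extension $v$ of it.

Give $K(u_1,\dots,u_n)$ the Gauss valuation, and let $L$ be its strict henselization. The value group is divisible, so $P=\operatorname{Gal}(L^{\rm sep}/L)$ is a pro-$p$ group. The fiber of $w$ over $u_i$ consists of $d$ points, rational over $L$ and with distinct specializations. Choose one of them, $a_i$, that specializes to the component belonging to $v$.

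The group $P$ permutes the isomorphism classes of tame $G$-covers of $X_{\overline L}$ branched within $B\cup\{a_1,\dots,a_n\}$. It preserves the classes of the canonical inertia generators. For such a cover, call $i$ *good* if the inertia generators above $a_i$ have centralizer in $G$ of order prime to $p$.

**Lemma 3.3.** *Fix $\nu$, and let $n$ be sufficiently large. Suppose the $P$-orbit of such a cover $Y$ has size at most $p^\nu$, and at most $\nu$ indices are not good. Then $Y$ is unramified at $v$.*

*Proof.* Let $L_1$ be the fixed field of the stabilizer of $Y$. Some index is good, so the automorphism group of the $G$-cover has order prime to $p$. By the Schur–Zassenhaus theorem, $Y$ descends to $L_1$.

Let $i$ be good, with inertia generator $\gamma$ of order $e_i$. The absolute Galois group of $L_1$ acts on the points above $a_i$ through a homomorphism to $C_G(\gamma)/\langle\gamma\rangle$, which must be trivial. So these points are rational. In particular, every geometric component of $Y$ is defined over $L_1$. Replace $Y$ by one component, with group $H$, and put $D=d|H|$.

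We may complete $L_1$. Its residue field $\kappa$ is as in §3.1. By the stability theorem ([BGR, 5.3.2], [Ku]), both $L_1$ and $L_1(w)$ are defectless. As the value group is divisible, the Grauert–Remmert finiteness theorem [BGR, 6.4.3] applies to the normalization $\mathcal Y$ of $\mathbb P^1_{\mathcal O_{L_1}}$ in $L_1(Y)$. It is finite with reduced special fiber $\overline Y$, and hence locally free of degree $D$ over $\mathbb P^1_{\mathcal O_{L_1}}$. If $C$ is the normalization of $\overline Y$, then
$$-2\chi(\mathcal O_C)=2g_Y-2-2\sum_y\delta_y,\qquad \delta_y=\dim_\kappa(\mathcal O_C/\mathcal O_{\overline Y})_y .$$

Suppose that $Y$ is ramified at $v$. Then all components of $C$ above $v$ are inseparable over $\mathbb P^1_\kappa$, so their local degrees are divisible by $p$.

Let $i$ be good, and let $y\in\overline Y$ lie above the specialization of $a_i$. By flatness, $y$ is the specialization of $s_y\ge1$ points above $a_i$. So $y$ is $\kappa$-rational, and $\overline Y\to\mathbb P^1_\kappa$ has local degree $e_is_y$ at $y$. Let $m_y$ be the sum of the degrees of the points of $C$ above $y$. Since $y$ is rational, $\delta_y\ge m_y-1$. Therefore
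$$2\delta_y+s_y-m_y\ \ge\ \delta_y+s_y-1\ \ge\ 1.\tag{3.1}$$
For the last inequality, note that if $\delta_y=0$ and $s_y=1$, then $C$ has local degree $e_i$ at $y$, which is prime to $p$.

Let $s_i$ be the number of geometric points of $Y$ above $u_i$. Exactly $D-|H|$ of them do not lie above $a_i$. The corresponding points of $C$ have total degree at most $D-|H|$. Use (3.1) for the good indices, and bound each other fiber of $\Sigma_C\to\Sigma$ by $D$. This gives
$$-2\chi(\mathcal O_C)+\deg\Sigma_C\le 2g_Y-2+\sum_is_i+(\nu+2)D-(n-\nu).$$
The Hurwitz formula for $Y\to X_{L_1}$ gives $2g_Y-2+\sum s_i\le nD+|G|(2g+|B|)$. Comparing with Lemma 3.2, we find
$$n-\nu\le |G|(2g+|B|)+D(2\nu+2+\log_pD).$$
Since $D\le d|G|$, this is false for large $n$. ∎

**Corollary 3.4.** *Weight the points of $B$ by fixed class functions, and each $a_i$ by $e$. In the sum $N$ for $X_{\overline L}$, the contribution of the covers ramified at $v$ tends $p$-adically to $0$ as $n\to\infty$.*

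*Proof.* We may assume that all weights are integral. The covers in one $P$-orbit contribute equally. Fix $\nu$, and take $n$ as in Lemma 3.3. Each orbit of ramified covers either has size divisible by $p^{\nu+1}$, or has more than $\nu$ indices that are not good. In the second case its weight is divisible by $p^{\nu+1}$, by (2.1). ∎

### 3.3. Degeneration

*Proof of Theorem 3.1.* We may replace $\chi$ by $e$. Write $\varphi=(\varphi_1,\dots,\varphi_{r-1})$. Let $A_n$ be the sum $N$ for $X$ with weights $\varphi$ at $b_1,\dots,b_{r-1}$ and weight $e$ at $n$ independent generic points. We compute the $p$-adic limit of $A_n$ in two ways.

First lift $X$ and its marked points to $W(k)$, together with a finite separable map to $\mathbb P^1$. Such a map is obtained by lifting a pencil in a line bundle of large degree. Apply §3.2 with $v$ the valuation of the special fiber. In characteristic $0$ the full sum is $N_g(\varphi,e,\dots,e)=N_g(\varphi,e)$, since $e$ is idempotent. By §2.1, the covers unramified at $v$ contribute $A_n$. So Corollary 3.4 gives
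$$\lim A_n=N_g(\varphi,e).\tag{3.2}$$

Next take $K=\overline{k((\varpi))}$ and $X_K=X\times_kK$. Choose a function $w_0$ on $X$ with only simple zeros, one of which is $b_r$. Put $w=w_0/\varpi$. The residue disc of $b_r$ is $|w|<|\varpi|^{-1}$. Let $v$ be the Gauss valuation of its subdisc $|w|\le1$, and apply §3.2 with $B=\{b_1,\dots,b_{r-1}\}$. The $a_i$ are independent generic points over $k$, so the full sum is now $A_n$. We work over the completion of $\overline L$, which contains a copy of its residue field $k'$.

We claim that a cover $Y$ unramified at $v$ agrees, outside the disc $|w|\le1$, with a tame cover of $X\setminus\mathbf b$ defined over $k$. The reduction of $Y$ at $v$ determines a $G$-torsor over $k'((1/w))$. By the Katz–Gabber theorem [Ka], this torsor extends to a $G$-torsor on $\mathbb G_{m,k'}$ that is tame at $0$. Let $Y_0$ be its constant lift.

The cover $\operatorname{Isom}_G(Y,Y_0)$ is unramified at $v$, and its reduction has a branch of degree one above $\infty$. It therefore has a section over a thin annulus $1<|w|<1+\epsilon$ (see [BL, §2]). Use this section to replace $Y$ by $Y_0$ on the disc $|w|\le1$. By rigid GAGA, the result is an algebraic $G$-cover, tame and branched within $\mathbf b$. It is defined over $k$ by §2.1, which proves the claim.

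In particular, $Y$ is a tame Kummer cover over the annulus $1<|w|<|\varpi|^{-1}$. Hence the covers unramified at $v$ are exactly the lifts of the tame admissible covers of $X\cup\mathbb P^1$, where $b_r$ is glued to $\infty$. By van Kampen's theorem [Sa], they are classified by the amalgam of the two tame fundamental groups along mutually inverse inertia generators. Their contribution is
$$\sum_{\mathcal C}\frac1{|\mathcal C|}\,N(X,\mathbf b;\varphi,1_{\mathcal C})\;N\big(\mathbb P^1,(\infty,u_1,\dots,u_n);1_{\mathcal C^{-1}},e,\dots,e\big),$$
where $\mathcal C$ runs over the classes of elements of order prime to $p$. By (3.2) for $\mathbb P^1$, the last factor tends to $|\mathcal C|\,e(\mathcal C)$. Corollary 3.4 now gives $\lim A_n=N(X,\mathbf b;\varphi,e)$. Compare this with (3.2). ∎

Take $r=3$ and $\Pi=\pi_1^t(X\setminus\mathbf b)$. We use the theorem in the following form.

**Corollary 3.5.** *Let $J$ be a finite group. Let $x\in J$, and let $\mathcal U\subseteq J$ be a union of conjugacy classes, all these elements having order prime to $p$. Let $\phi$ be a linear combination of irreducible characters with a common codegree $\Delta$ prime to $p$. Then*
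$$\sum_{\substack{\rho:\ \Pi\to J\\ \rho(\gamma_1)=x,\ \rho(\gamma_2)\in\mathcal U}}\phi\big(\rho(\gamma_3)^{-1}\big)=\Delta^{2g}\sum_{y\in\mathcal U}\phi(xy).$$

*Proof.* Both sides depend only on the class of $x$. So by Theorem 3.1 we may replace $\Pi$ by $\Gamma_{g,3}$. By Frobenius's formula, $\sum_{\alpha,\beta\in J}[\alpha,\beta]$ acts as the scalar $\Delta^2$ on each of the representations involved. ∎

## 4. Tame covers with group of Lie type

We use the notation of §2.3. Until the proof of Theorem 4.4, we assume that $\ell\ne p$. In characteristic $2$ we regard $B_n$ as $C_n$.

### 4.1. A torus of order prime to $p$

The group $G$ has maximal tori of the following orders. Here $\varepsilon=\pm1$ and $\Phi_i=\Phi_i(q)$.

| Type | Orders of $T$ |
|---|---|
| $A_{n-1}^\varepsilon$ | $(q^n-\varepsilon^n)/(q-\varepsilon)$ and $q^{n-1}-\varepsilon^{n-1}$ |
| $B_n$, $C_n$, and $E_7$ with $n=7$ | $q^n\pm1$ |
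| $D_n^\varepsilon$ | $q^n-\varepsilon$ and $(q^a+\varepsilon)(q^{n-a}+1)$, for $a=\lfloor n/2\rfloor-1,\ \lfloor n/2\rfloor$ |
| $G_2$ | $\Phi_3$ and $\Phi_6$ |
| ${}^3D_4$ | $\Phi_{12}$ and $\Phi_3^2$ |
| $F_4$ | $\Phi_{12}$ and $\Phi_8$ |
| $E_6^\varepsilon$ | $q^6+\varepsilon q^3+1$ and $\Phi_{12}\cdot(q^2+\varepsilon q+1)$ |
| $E_8$ | $\Phi_{15}$ and $\Phi_{30}$ |
| ${}^2B_2$, ${}^2G_2$ | $q^2\pm\sqrt\ell\,q+1$ |
| ${}^2F_4$ | $q^4+q^2+1\pm\sqrt2\,(q^3+q)$ |

Each of these tori has split rank at most one. So it lies either in no proper $\sigma$-stable parabolic subgroup, or in exactly two, which are opposite.

**Lemma 4.1.** *For at least one of the listed tori, $|T/Z|$ is prime to $p$.*

*Proof.* Outside types $A$ and $D$, the two values of $|T/Z|$ are coprime by inspection.

In type $A$, suppose $p$ divides both values. Then $p\mid q-\varepsilon$, and hence $p\mid n$. The second value then has the same $p$-part as $(q-\varepsilon)/(n,q-\varepsilon)$, so $(q-\varepsilon)_p>n_p\ge p$. It follows that the order of the first torus has $p$-part $n_p=|Z|_p$, a contradiction.

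In type $D$ we have $|Z|=(4,q^n-\varepsilon)$. Suppose the first torus fails.

* Let $p$ be odd and $\varepsilon=1$. The torus indexed by $a$ fails only if $q^a\equiv-1\pmod p$. This cannot hold for two consecutive values of $a$.
* Let $p$ be odd and $\varepsilon=-1$. That torus fails only if $q^a\equiv1\pmod p$. This is false for odd $a$, since $q$ has even order modulo $p$.
* Let $p=2$, so that $8\mid q^n-\varepsilon$. Take $a$ even if $\varepsilon=1$, and odd if $\varepsilon=-1$. Then $q^a+\varepsilon$ and $q^{n-a}+1$ are both $2$ modulo $4$, while $|Z|=4$. ∎

Fix such a torus. Let $\Theta$ be the set of characters of $T/Z$ in general position.

### 4.2. Generic elements

To certain maximal subgroups $M$ of $G$ we attach a proper connected $\sigma$-stable subgroup $\mathbf M$ of maximal rank, with $M=N_G(\mathbf M)$. We do this compatibly with conjugation.

* If $M$ is parabolic, $\mathbf M$ is the corresponding parabolic subgroup.
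* In bounded rank, the other $\mathbf M$ are the groups $\mathbf K^\circ$ of Theorem 2.1(a). They are reductive by the Borel–Tits theorem.
* In large rank, let $V$ be the natural module over $\overline{\mathbb F}_\ell$. If $M$ stabilizes a nondegenerate subspace, or is imprimitive or of extension field type, then it permutes the summands of a decomposition of $V$. Let $\mathbf M$ be the identity component of the stabilizer of all the summands, provided it has maximal rank. To an orthogonal subgroup of a symplectic group in characteristic $2$ we attach the connected orthogonal group. All these groups are reductive.

Call $t\in G$ *generic* if it is regular semisimple and every maximal subgroup $M\ni t$ has an attached group $\mathbf M$ containing $t$. In that case $\mathbf M$ contains the torus $C_{\mathbf G}(t)$. Genericity is preserved by conjugation and by multiplication by $Z$.

**Lemma 4.2.** *If $|G|$ exceeds an absolute constant, there is a nonzero $W_T$-invariant function $f$ in the span of $\Theta$ that is supported on generic elements.*

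*Proof.* The invariant functions in the span of $\Theta$ form a space of dimension $|\Theta|/|W_T|$. Each nongeneric element of $T/Z$ imposes one linear condition. So it suffices to show that $\Theta$ contains a proportion $1-o(1)$ of the characters of $T/Z$, and that the proportion of nongeneric elements in $T$ is $o(1/|W_T|)$.

Let $V$ be the natural module in large rank, and the adjoint module in bounded rank. Let $m$ be the least order of $(\mu-\mu')|_T$, for distinct weights $\mu,\mu'$ of $V$. We use two observations.

First, any $1\neq\tau\in W_T$ moves some weight, so $|[T,\tau]|\ge m$. The proportion of characters of $T/Z$ outside $\Theta$ is therefore at most $|W_T||Z|/m$.

Second, let a conjugation-invariant set of regular semisimple elements have density $\delta$ in $G$. Then it has density at most $|W_T|\delta$ in $T$.

*Large rank $n$.* Here $|W_T|=O(n^2)$ and $|Z|=O(n)$. Apart from at most one fixed weight, the weights fall into $\sigma$-cycles corresponding to the factors $q^a\pm1$ in the table, with $a\ge n/2-2$. Within the factor $q^a\pm 1$, a ratio of two distinct weights has the form $t\mapsto t^{q^j\pm1}$, up to an automorphism. Its kernel has order at most $q^{a/2}+1$. Ratios between different factors, or with the fixed weight, have image of order at least a constant times $q^{a-1}$. Thus $m\ge2^{n/5}$ for large $n$.

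Consequently, all but an exponentially small proportion of the $t\in T$ have the following property: no ratio of two of the eigenvalues of $t$ on $V$ has order at most $\dim V$. Such a $t$ is regular, and every $t$-stable subspace is $\mathbf T$-stable. It cannot permute $c>1$ summands of a decomposition of $V$ cyclically, because $t^c$ would then have a repeated eigenvalue. In type $D$ it has no eigenvalue $\pm1$, so it fixes no nonsingular line. In characteristic $2$ it has odd order, so it lies in the identity component of any orthogonal group containing it.

Such a $t$ is therefore generic unless it lies in one of the subgroups of Theorem 2.1(b). By the second observation, this happens for an exponentially small proportion. This proves the lemma above some fixed rank, for all $q$.

*Bounded rank.* The character group of $T$ is $X(\mathbf T)/(\sigma-1)X(\mathbf T)$, and $\sigma-1$ multiplies lengths by at least $q-1$. So $m\to\infty$ with $q$. In particular, almost all elements of $T$ are regular. As $|W_T|$ and $|Z|$ are bounded, the two observations and Theorem 2.1(a) complete the proof.

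The list of tori does not depend on $p$, so neither does the bound. ∎

Fix such an $f$, and put
$$\phi=\operatorname{Ind}_T^Gf=R_T^Gf .$$
This is a class function on $S$ supported on generic elements. Choose $x\in T$ with $f(x)\neq0$. Then $x$ is generic, and $\phi(x)=|W_T|f(x)\ne0$.

The next lemma is the reason for this choice of $\phi$. A character of defect zero need not restrict to a sum of such characters, but $\phi$ behaves well on all the subgroups that we need.

**Lemma 4.3.** *Let $M_1,\dots,M_j$ be maximal subgroups containing $x$, where $j\ge0$. Put $J=\bigcap M_i$, $\mathbf J=(\bigcap\mathbf M_i)^\circ$ and $J_0=\mathbf J^\sigma$. Then $\phi|_J$ is a linear combination of irreducible characters of $J/Z$ of codegree $|J_0|_\ell\,|T/Z|$. This number is prime to $p$.*

*Proof.* If $J$ contains a generic element of a conjugate $T'$ of $T$, then $\mathbf T'\subseteq\mathbf J$. By Mackey's formula, $\phi|_J$ is thus a sum of functions $\operatorname{Ind}_{T'}^Jf'$, where $(\mathbf T',f')$ is $G$-conjugate to $(\mathbf T,f)$ and $\mathbf T'\subseteq\mathbf J$.

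Let $\mathbf R$ be the unipotent radical of $\mathbf J$, and let $L=(\mathbf J/\mathbf R)^\sigma$. A regular element of $T'$ has trivial centralizer in $\mathbf R$. So $\operatorname{Ind}_{T'}^{J_0}f'$ is the inflation of $\operatorname{Ind}_{T'}^Lf'=R_{T'}^Lf'$. It is a combination of the irreducible characters $\psi_0=\pm R_{T'}^L\theta'$, where $\theta'$ is trivial on $Z$ and in general position *for $G$*.

Suppose $h\in J$ fixes $\psi_0$. Then $(\mathbf T',\theta')$ and its $h$-conjugate have conjugate images in $L$. The $\sigma$-stable maximal tori of $\mathbf T'\mathbf R$ are conjugate under $\mathbf R^\sigma$, so the two pairs are conjugate under $J_0$. The stabilizer of $(\mathbf T',\theta')$ in $G$ is $T'$, and hence $h\in J_0$.

Since $J_0$ is normal in $J$, it follows that $\operatorname{Ind}_{J_0}^J\psi_0$ is irreducible. Its degree is $[J:J_0]\,|L|_{\ell'}/|T|$, which gives the stated codegree. ∎

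### 4.3. Connected covers

**Theorem 4.4.** *There is an absolute constant $c$ such that, for every $p$ and every curve $U/k$ with at least three punctures, every simple group $S$ of Lie type with $|S|>c$ is a quotient of $\pi_1^t(U)$.*

*Proof.* Filling in punctures, we may assume that $\pi_1^t(U)=\Pi$.

Suppose first that $\ell=p$. The Steinberg character $\mathrm{St}$ of $S$ has defect zero and is nonzero on semisimple elements. Take $x,y$ as in Theorem 2.1(c), and let $\mathcal U$ be the class of $y$. Then
$$\sum_{y'\in\mathcal U}\mathrm{St}(xy')=|\mathcal U|\,\mathrm{St}(x)\mathrm{St}(y)/\mathrm{St}(1)\ne0.$$
By Corollary 3.5, some $\rho:\Pi\to S$ has $\rho(\gamma_1)=x$ and $\rho(\gamma_2)\in\mathcal U$. It is surjective.

Now let $\ell\ne p$, with $\phi$ and $x$ as in §4.2. Let $\mathcal U$ be a class of regular unipotent elements of $G$, identified with its image in $S$.

No element $u\in\mathcal U$ lies in a proper connected reductive subgroup $\mathbf M$ of maximal rank. Indeed, choose a Borel subgroup of $\mathbf M$ containing $u$, and a Borel subgroup of $\mathbf G$ containing that one. The element $u$ has a nontrivial component in each simple root subgroup. So $\mathbf M$ contains all these root subgroups and their opposites, and therefore equals $\mathbf G$.

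For $J$ as in Lemma 4.3, let $A(J)$ be the sum of $\phi(\rho(\gamma_3)^{-1})$ over all $\rho:\Pi\to J/Z$ with $\rho(\gamma_1)=xZ$ and $\rho(\gamma_2)\in\mathcal U$. The element $xZ$ has order prime to $p$ by Lemma 4.1. So Corollary 3.5 and Lemma 4.3 give
$$A(J)=\big(|J_0|_\ell\,|T/Z|\big)^{2g}\sum_{y\in\mathcal U\cap J}\phi(xy).\tag{4.1}$$
There are three cases.

(i) *Some $M_i$ is not parabolic.* Suppose $y\in\mathcal U\cap J$ and $\phi(xy)\ne0$. Then $x$ and $xy$ are generic, so both lie in $\mathbf M_i$. Hence so does $y$, which is impossible. Thus $A(J)=0$.

(ii) *$J$ is the intersection of two opposite parabolic subgroups.* Then $\mathcal U\cap J$ is empty, and $A(J)=0$.

(iii) *$J$ is $G$ or a parabolic subgroup.* Then $J=J_0$ and $|J_0|_\ell=|G|_\ell$. Each irreducible character $\psi$ found in the proof of Lemma 4.3 induces to a character $\chi=\pm R_T^G\theta$ with $\theta\in\Theta$. By Frobenius reciprocity,
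$$\frac1{\psi(1)}\sum_{y\in\mathcal U\cap J}\psi(y)=\frac{|\mathcal U|\,\chi(u)}{\chi(1)}=:\omega\qquad(u\in\mathcal U).$$
The number $\omega$ is independent of $\theta$ and of $J$. It is nonzero, since $\chi(u)\equiv\chi(1)\not\equiv0\pmod\ell$. Thus $\sum_{y\in\mathcal U\cap J}y$ acts as the scalar $\omega$ in each $\psi$, and (4.1) becomes
$$A(J)=\big(|G|_\ell\,|T/Z|\big)^{2g}\,\omega\,\phi(x)=A(G)\ne0 .$$

Apply inclusion–exclusion to the maximal subgroups containing $x$. The part of $A(G)$ contributed by surjective $\rho$ is $A(G)$ if $\mathbf T$ lies in no proper stable parabolic subgroup. Otherwise it is $A(G)-2A(G)=-A(G)$. In both cases it is nonzero, so a surjection exists. ∎

## 5. Three-point covers

Alternating groups need not have characters of defect zero. Over $\mathbb P^1$ we can use explicit equations instead.

**Lemma 5.1.** *Let $m\ne p$ be a prime, and let $u_0,\dots,u_m\in k$ be distinct. Let $a_0,\dots,a_m$ be integers prime to $p$, with sum $0$ and greatest common divisor $1$. Suppose that the positive $a_i$ have sum $n\ge m+3$, and that*
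$$F(w)=\prod(1-u_iw)^{a_i}\equiv1\pmod{w^m}.$$
*If $m$ is odd, suppose also that the number of positive $a_i$ is congruent to $n$ modulo $2$. Then there is a connected tame three-point $A_n$-cover over $k$.*

*Proof.* The form $dF/F$ has $m+1$ simple poles. It therefore has $m-1$ zeros, all at $w=0$. So $F$ is a tame map of degree $n$, branched only over $0,1,\infty$, and its monodromy over $1$ is an $m$-cycle.

A cycle of prime length acts trivially on any system of blocks of size greater than one. The cover defined by such a system is then tame and branched only over $0$ and $\infty$. Its degree divides every $a_i$, so it is trivial. The monodromy group is thus primitive, and it contains $A_n$ by Jordan's theorem.

If $m$ is odd, the parity condition shows that the group is $A_n$. If $m=2$, the group is $S_n$. Its quadratic subcover is branched over $1$ and exactly one of $0,\infty$. That subcover is a projective line, over which the Galois closure is an $A_n$-cover with three branch points. ∎

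**Proposition 5.2.** *For all $n$ beyond an absolute constant, and for all $p$, the group $A_n$ is the Galois group of a tame three-point cover over $\overline{\mathbb F}_p$.*

*Proof.* We apply Lemma 5.1. Suppose first that $p\ge7$. For $m\le5$, the congruence on $F$ says that $\sum a_iu_i^j=0$ for $0<j<m$. Use the following data.

* If $p\nmid n$, take $(a_i)=(a,n-a,-n)$ and $(u_i)=(n-a,-a,0)$, where $(a,n)=1$ and $p\nmid a(n-a)$. One can take $a=1$ unless $n\equiv1\pmod p$. In that case take $a=2$, $n/2+1$ or $n/2+2$, according as $n$ is odd, $0$ modulo $4$, or $2$ modulo $4$.
* If $p\mid n$ and $n$ is even, take $(a_i)=(1,n-1,-2,2-n)$ and $(u_i)=(2,-2,1,-1)$.
* If $p\mid n$ and $n$ is odd, take $(a_i)=(1,2,n-3,-1,-2,3-n)$ and $(u_i)=(-5,4,1,5,-4,-1)$.

For $p=2,3,5$, take $(m,Q)=(7,8),(61,81),(71,125)$ respectively, and let $u$ run over $\mu_m\cup\{0\}$. The order of $p$ modulo $m$ is $3,10,5$ respectively. So the equations
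$$\sum_{u\in\mu_m}b_uu^j=0\qquad(0<j<p)$$
impose at most $3,20,20$ linear conditions on $b\in\mathbb F_p^{\mu_m}$, and they have a nonconstant solution. For any solution $b$ and any unit $c$ modulo $Q$, consider exponents satisfying
$$a_u\equiv c+(Q/p)\,b_u\pmod Q\quad(u\in\mu_m),\qquad a_0=-\sum_{u\in\mu_m} a_u .$$
They are prime to $p$. They give $F\equiv1\pmod{w^m}$, because $\prod(1-uw)=1-w^m$, because $\prod(1-uw)^{b_u}\equiv1\pmod{w^p}$, and because $Q>m$.

We now choose $b$, $c$ and a nonempty proper subset $I\subset\mu_m$ such that $|I|\equiv n\pmod2$ and $\sum_Ia_u\equiv n\pmod Q$. Let $p^i=(n,Q/p)$. Take $|I|=p^i$, or $|I|=2p^i$ if $p$ is odd and $n$ is even. If $Q\nmid n$, take $b=0$ and solve for $c$. If $Q\mid n$, take $c=1$ and $b$ nonconstant. Then $I$ can be chosen with $\sum_Ib_u\ne0$, and rescaling $b$ gives the congruence.

For large $n$, choose the exponents in these residue classes to be positive with sum $n$ on $I$, and negative with sum $-n$ off $I$. There are at least three negative exponents, so two of them can be fixed in advance to be coprime. ∎

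**Corollary 5.3.** *There is an absolute constant $c'$ such that, for every prime $p$, every nonabelian finite simple group of order greater than $c'$ is the Galois group of a tame three-point cover of $\mathbb P^1$ over $\overline{\mathbb F}_p$.*

*Proof.* Combine Theorem 4.4, Proposition 5.2 and the classification of finite simple groups. ∎

**Remark 5.4.** Tame covers lift to characteristic $0$. So for every $p$, each of these groups has a three-point cover over $\overline{\mathbb Q}$ with good reduction at a prime above $p$, whatever its $p$-Sylow subgroups are.

**Remark 5.5.** Some exceptions are necessary. The triangle groups with all indices at most $3$ are solvable, so $A_5\cong PSL_2(5)$ has no connected tame three-point cover in characteristic $5$. We have not made $c$ and $c'$ explicit. The argument also leaves open the case of curves with at most two punctures, and that of alternating groups over curves of positive genus.
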